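\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem*{Remark}{Remark}
\newtheorem*{Claim}{Claim}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\cA{{\cal A}}
\def\cM{{\cal M}}
\def\cN{{\cal N}}
\def\cU{{\cal U}}
\def\cX{{\cal X}}
\def\CR{{\rm CR}}
\def\e{{\rm e}}
\def\eps{\varepsilon}

\begin{document}

\title{On the hyperbolicity of stable dissipative evolution equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the $C^1$ stability conjecture for semilinear evolution equations with compact nonlinearity: if the dynamics on an attractor is structurally stable, then its chain recurrent set is hyperbolic. We also prove that $\Omega$-stability implies Axiom A. Equilibria are allowed, and neither an inertial manifold nor backward uniqueness is assumed. As a corollary, both statements hold for the two-dimensional Navier--Stokes equations and for damped wave equations.
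\end{abstract}

\section{Introduction}

Let $V\subset H$ be separable real Hilbert spaces, with $V$ dense in $H$ and $|v|_H\le|v|$, where $|\cdot|$ is the norm of $V$. Let $L$ generate a strongly continuous semigroup $S(t)$ on $H$ which restricts to one on $V$. We assume the following.

(S1) There are $M,c>0$ and $0\le\alpha<1$ such that, for $t>0$,
$$
\|S(t)\|_{V\to V}\le M\e^{-ct},\qquad \|S(t)\|_{H\to V}\le Mt^{-\alpha}\e^{-ct}.
$$

(S2) There are increasing finite-dimensional subspaces $V_n\subset V$ with dense union, and projections $P_n$ onto $V_n$ which are orthogonal in both $V$ and $H$ and commute with $S(t)$.

\noindent These conditions hold if $-L$ is positive and self-adjoint with compact resolvent and $V=D((-L)^\alpha)$. They also hold for the damped wave operator, with $V=H$.

Fix a bounded open set $U\subset V$. Denote by $\cX^1(U)$ the space of $C^1$ maps $F:U\to H$ with relatively compact image and bounded derivative, with the norm $\sup|F|_H+\sup\|DF\|$. Each $DF(x)$ is then a compact operator. We identify $F$ with the equation
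$$
\dot x=Lx+F(x),
$$
whose solutions are understood in the mild sense.

Suppose that $F$ has an \emph{attractor} $K\subset U$, that is, a nonempty compact invariant set which attracts a neighborhood of itself uniformly. Fix a small closed neighborhood $W$ of $K$. For $G$ close to $F$, let $\cA(G)$ be the set of solutions $\xi:\RR\to W$ of $G$, with the topology of locally uniform convergence. It is compact, and the shift $(\sigma_t\xi)(s)=\xi(s+t)$ is a flow on it. When backward uniqueness holds, this is just the flow on the continuation of $K$. Denote by $\CR(G)$ the chain recurrent set of the shift. Denote by $\Omega(G)$ the set of $\xi\in\cA(G)$ all of whose values are nonwandering points of the equation in $U$. Equilibria and periodic orbits in $\cA(G)$ are called \emph{critical elements}.

Every $\xi\in\cA(F)$ is of class $C^1$ (Lemma \ref{Lem:reg}). Let $\Phi_t(\xi):V\to V$, $t\ge0$, be the solution operator of $\dot v=Lv+DF(\xi(t))v$. A compact invariant set $\Lambda\subset\cA(F)$ is \emph{hyperbolic} if there are $C,\lambda>0$ and a continuous invariant splitting
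$$
V=E^s(\xi)\oplus\langle\dot\xi(0)\rangle\oplus E^u(\xi),\qquad\xi\in\Lambda,
$$
such that $E^u$ is finite-dimensional, $\Phi_t$ is invertible on $E^u$, and
$$
\|\Phi_t|_{E^s}\|\le C\e^{-\lambda t},\qquad\|(\Phi_t|_{E^u})^{-1}\|\le C\e^{-\lambda t},\qquad t\ge0.
$$

Two flows are \emph{equivalent} if there is a homeomorphism between their phase spaces which sends each orbit onto an orbit, up to an increasing reparametrization of time.

\begin{Definition}
The equation $F$ is \emph{structurally stable} if $\cA(G)$ is equivalent to $\cA(F)$ for every $G$ close to $F$ in $\cX^1(U)$. It is \emph{chain stable}, respectively \emph{$\Omega$-stable}, if the same holds with $\CR$, respectively $\Omega$, in place of $\cA$. It is a \emph{star equation} if all critical elements of all $G$ close to $F$ are hyperbolic.
\end{Definition}

The equivalence is not required to be close to the identity. Equivalences preserve chain recurrence, so structural stability implies chain stability.

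Palis and Smale \cite{PS} conjectured that a stable system on a closed manifold must be hyperbolic. In the $C^1$ topology this was proved by Ma\~n\'e \cite{M88} for diffeomorphisms and by Hayashi \cite{Hay} for flows. Both proofs start from the estimates on periodic orbits of star systems due to Pliss \cite{Pl}, Liao \cite{Li} and Ma\~n\'e \cite{M82}. Star flows themselves were later studied by Gan and Wen \cite{GW} in the absence of singularities, and by Shi, Gan and Wen \cite{SGW} in their presence.

In infinite dimensions, stability theory goes back to Hale, Magalh\~aes and Oliva \cite{HMO} and to Quandt \cite{Qu}. The published results that we know go from hyperbolicity to stability. Morse--Smale maps and semiflows are stable on their attractors \cite{HMO,Ol}, and hyperbolic sets of noninvertible maps persist \cite{LW}; see \cite{Ti} for a recent extension. Berger and Rovella \cite{BR}, and Berger and Kocsard \cite{BK}, single out the semiflows of partial differential equations as a setting where the theory has barely begun.

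In the opposite direction, the closest published results concern noninvertible maps of closed manifolds \cite{AMS,BR}. Some compactness is needed, since there are structurally stable linear operators which are not hyperbolic \cite{BM}. A reduction to finite dimension by an inertial manifold requires large spectral gaps, and without them such a manifold may not exist \cite{EKZ}. To our knowledge, the following form of the Palis--Smale conjecture has therefore remained open.

\vskip 4mm\noindent{\bf Conjecture.} {\em The recurrent dynamics of a $C^1$ stable dissipative evolution equation is hyperbolic.}\vskip 4mm

We prove it for the class $\cX^1(U)$.

\vskip 4mm\noindent{\bf Theorem A.} {\em If $F\in\cX^1(U)$ is structurally stable, or only chain stable, then $\CR(F)$ is hyperbolic. Moreover, it is the closure of the critical elements and a finite disjoint union of transitive sets.}\vskip 4mm

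A cycle among these sets would be chain recurrent. Thus Theorem A gives Axiom A and the no-cycle condition.

\vskip 4mm\noindent{\bf Theorem B.} {\em If $F\in\cX^1(U)$ is $\Omega$-stable, then $\Omega(F)$ is hyperbolic and is the closure of the critical elements.}\vskip 4mm

Behind both theorems is a criterion in terms of invariant measures. A \emph{periodic measure} is the invariant probability measure on a periodic orbit.

\vskip 4mm\noindent{\bf Theorem C.} {\em Let $F$ be a star equation, and let $\Lambda\subset\cA(F)$ be the support of an invariant measure, containing no equilibrium. Assume that every invariant probability measure on $\Lambda$ is a limit of periodic measures on $\Lambda$ whose periods tend to infinity. Then $\Lambda$ is hyperbolic.}\vskip 4mm

\noindent{\bf Corollary D.} {\em Theorems A and B apply to the global attractor of the Navier--Stokes equations in a smooth bounded plane domain, and to that of the damped wave equation with a dissipative subcubic nonlinearity in a smooth bounded domain of $\RR^3$.}\vskip 4mm

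\begin{Remark}
Stability refers to all perturbations in $\cX^1(U)$, including nonlocal ones. We claim nothing for narrower classes, such as changes of the external force. We do not treat strong transversality, the no-cycle condition under $\Omega$-stability alone, or the converse implications.
\end{Remark}

Galerkin approximation and Hayashi's theorem determine the topological type of a stable equation. They do not give its hyperbolicity, since an equivalence carries no information on derivatives and the constants of the approximations could degenerate. For this we use the scheme of Shi, Gan and Wen \cite[Lemma 4.5 and Section 5]{SGW}. One passes the periodic estimates to all invariant measures, shows that the index is homogeneous because it cannot jump in a connected family, and recovers uniform hyperbolicity from the measures. Here the connected family is the set of invariant measures itself. In finite dimension, periodic data were combined with shadowing in a related way in \cite{COP,WGW}.

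The main new ingredient is a proof of the periodic estimates which needs neither a bound on the dimension, nor invertibility, nor arbitrary perturbations of the time-one map. It uses rank-one feedback, as in the theory of stability radii \cite{HP}, together with Schottky's theorem.

Section 3 derives the results above from two technical theorems, whose proofs occupy Sections 4 and 5.

\section{Preliminaries}

\subsection{Flows associated to an equation}

Put $Q_n=I-P_n$ and $K(G)=\{\xi(0):\xi\in\cA(G)\}$. Every $\xi\in\cA(G)$ satisfies
\begin{equation}\label{eq:mild}
\xi(t)=\int_0^\infty S(s)G(\xi(t-s))\,ds.
\end{equation}
If the values of $G$ lie in a given compact subset of $H$, the functions \eqref{eq:mild} are equicontinuous and take values in a fixed compact subset of $V$. The following facts are standard \cite[Chapter 3]{Ha}.

\begin{Lemma}\label{Lem:usc}
For $G$ close to $F$, the set $K(G)$ is an attractor of $G$ in the interior of $W$. Each neighborhood of $K(G)$ contains $K(G')$ whenever $\sup|G'-G|_H$ is small enough.
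\end{Lemma}

The next lemma is in the spirit of \cite{HR}.

\begin{Lemma}\label{Lem:reg}
Every $\xi\in\cA(F)$ is a $C^1$ curve in $V$, the vector $\dot\xi(0)$ depends continuously on $\xi$, and $\Phi_t(\xi)\dot\xi(0)=\dot\xi(t)$. For fixed $t$, the operator $\Phi_t(\xi)$ is norm continuous in $\xi$, and $\Phi_t(\xi)-S(t)$ is compact.
\end{Lemma}

\begin{proof}
The operators $DF(x)$, $x\in K$, form a compact set of compact operators. So $a_n=\sup_K\|Q_nDF\|\to0$. Let $v_h=(\sigma_h\xi-\xi)/h$. By \eqref{eq:mild},
$$
\sup|Q_nv_h|\le C(a_n+o(1))\sup|v_h|\qquad(h\to0),
$$
uniformly in $\xi$ and $n$. For fixed $n$, $P_nv_h$ converges uniformly to $LP_n\xi+P_nF(\xi)$. Taking one large $n$, we see that $v_h$ is uniformly bounded. Letting then $n\to\infty$, we see that $v_h$ is uniformly Cauchy as $h\to0$. This gives the assertions on $\dot\xi$.

Norm continuity follows from Gronwall's inequality. Finally, $Q_n(\Phi_t-S(t))$ has norm $O(a_n)$, which gives compactness.
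\end{proof}

Let $\pi(\xi)$ be the orthogonal projection of $V$ onto $\cN(\xi)=\dot\xi(0)^\perp$. The \emph{linear Poincar\'e flow} is
$$
\Psi_t(\xi)=\pi(\sigma_t\xi)\Phi_t(\xi)\pi(\xi).
$$
If a compact invariant set $\Lambda$ contains no equilibrium, then $\dot\xi(0)\ne0$ on $\Lambda$, since otherwise $\xi$ would be eventually constant. So $\pi$ and $\Psi_t$ are norm continuous on $\Lambda$.

\begin{Lemma}\label{Lem:normal}
Let $\Lambda$ be compact, invariant and without equilibria. Assume that there is a continuous invariant splitting $\cN=\cN^s\oplus\cN^u$ over $\Lambda$, with $\dim\cN^u<\infty$, such that $\Psi_t|_{\cN^s}$ and $(\Psi_t|_{\cN^u})^{-1}$ decay exponentially. Then $\Lambda$ is hyperbolic.
\end{Lemma}

\begin{proof}
For $v\in\cN^s\oplus\langle\dot\xi(0)\rangle$, write $\Phi_jv=\Psi_jv+c_j(v)\dot\xi(j)$. Then $|c_{j+1}(v)-c_j(v)|\le C|\Psi_jv|$. So $c_j$ converges exponentially fast to a functional, continuous in $\xi$, which equals $1$ on $\dot\xi(0)$. Its kernel is $E^s$. On $\cN^u\oplus\langle\dot\xi(0)\rangle$ the flow $\Phi_t$ is invertible, and the same argument for $j\to-\infty$ gives $E^u$.
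\end{proof}

Let $\xi$ be periodic with minimal period $T$. Write $\pi_t$ and $\cN_t$ for $\pi$ and $\cN$ at $\sigma_t\xi$, and $\Psi(t,s)=\Psi_{t-s}(\sigma_s\xi)$. A \emph{linear perturbation} along $\xi$ is a strongly continuous $T$-periodic family of operators $\beta(t)=\pi_t\beta(t)\pi_t$ on $V$. We put $\|\beta\|=\sup_t\|\beta(t)\|$. Adding $\beta(t)$ to $DF(\xi(t))$ in the linearized equation replaces $\Psi$ by the solution $\Psi^\beta(t,s):\cN_s\to\cN_t$ of
\begin{equation}\label{eq:duh}
\Psi^\beta(t,s)=\Psi(t,s)+\int_s^t\Psi(t,r)\beta(r)\Psi^\beta(r,s)\,dr.
\end{equation}
The same formula relates $\Psi^{\beta+\beta'}$ to $\Psi^\beta$. It shows the following.

\vskip 2mm
(Q) {\em If $\beta'$ takes values in a $\Psi^\beta$-invariant family of closed subspaces, then this family is invariant under $\Psi^{\beta+\beta'}$, and the action on the quotient does not change.}
\vskip 2mm

We call $\Psi^\beta$ \emph{hyperbolic} if its return map $\Psi^\beta(T,0)$ has no spectrum on the unit circle. Its \emph{index} is then the dimension of the unstable space. For an equilibrium we use the same language, with $\pi=I$, $T=1$ and constant $\beta$. If $\Psi$ is hyperbolic with finite index, then the critical element is a hyperbolic set. For a periodic orbit this follows from Lemma \ref{Lem:normal}, because the Riesz projections of $\Psi_T(\sigma_t\xi)$ are norm continuous in $t$.

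\subsection{Finite-dimensional equations}

An equation $G$ is \emph{finite-dimensional} if, near $K(G)$, it has the form $g\circ P_n$ with $g$ taking values in $V_n$. Then $K(G)\subset V_n$ by \eqref{eq:mild}. Near $K(G)$, the semiflow is the product of the ordinary differential equation $\dot x=Lx+g(x)$ on $V_n$ and the contraction $S(t)$ on $Q_nV$. Let $B_\delta$ be the open $\delta$-neighborhood of $K$.

\begin{Lemma}\label{Lem:gal}
Given $r>0$, there are $\delta,\delta'>0$ and, for all large $n$, equations $G_n\in\cX^1(U)$ such that $\|G_n-F\|\le r/2$ and $G_n=P_nFP_n$ on $B_\delta$, with the following property. If $h:V_n\to V_n$ is $C^1$ with bounded derivative and $\sup|h|_H\le\delta'$, then $K(G_n+hP_n)\subset B_\delta$. In particular $G_n+hP_n$ is finite-dimensional.
\end{Lemma}

\begin{proof}
Fix $a>0$. Choose $\delta\le1$ such that $B_{4\delta}\subset W$, and $\|DF(x)-DF(y)\|\le a$ for $y\in K$ and $|x-y|\le4\delta$. Put $R_n=P_nFP_n-F$. Uniformly for $y\in K$, we have $P_ny\to y$, $R_n(y)\to0$ and $P_nDF(y)P_n\to DF(y)$. So for large $n$ we have $\|DR_n\|\le3a$ and $|R_n|_H\le10a\delta$ on $B_{3\delta}$.

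Take a $C^1$ function $\chi:V\to[0,1]$, equal to $1$ on $B_\delta$ and supported in $B_{3\delta}$, with $\|D\chi\|\le10/\delta$. One can use a function of $P_jx$ times a function of $|Q_jx|$, where $|Q_jy|\le\delta/10$ on $K$. Let $G_n=F+\chi R_n$. Then $\|G_n-F\|$ is at most an absolute constant times $a$, so at most $r/2$ if $a$ is small.

All the $G_n$ take values in one compact subset of $H$, and $G_n\to F$ uniformly on compact sets. Let $\sup|h_n|_H\to0$ and $\xi_n\in\cA(G_n+h_nP_n)$. By \eqref{eq:mild}, a subsequence of $\xi_n$ converges to an element of $\cA(F)$. This proves the last property.
\end{proof}

\subsection{Known results for flows}

We need two results on $C^1$ vector fields on closed manifolds.

\begin{Theorem}[\cite{Hay}]\label{Thm:hay}
If a vector field is $C^1$ $\Omega$-stable, then its nonwandering set is hyperbolic and is the closure of its critical elements. Hence it is a finite disjoint union of equilibria and of transitive basic sets without equilibria.
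\end{Theorem}

\begin{Lemma}[\cite{BC,Cr}]\label{Lem:gen}
For a $C^1$ generic vector field, the chain recurrent set is the closure of the critical elements.
\end{Lemma}

Sigmund \cite{Si} proved that the periodic measures are dense among the invariant probability measures of a basic set. This property survives an equivalence.

\begin{Lemma}\label{Lem:sig}
Let a flow $\sigma_t$ on a compact metric space $\Lambda$ be equivalent to the flow $\psi_t$ on a basic set $\Lambda'$ which is not a critical element. Then $\Lambda$ is the support of an invariant measure. Every invariant probability measure on $\Lambda$ is a limit of periodic measures whose periods tend to infinity.
\end{Lemma}

\begin{proof}
Periodic orbits are dense in $\Lambda$, which gives the first assertion. The second holds for $\Lambda'$ by Sigmund's theorem. Indeed, $\Lambda'$ has finitely many periodic orbits of bounded period, and its convex set of invariant measures has no isolated point.

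Write the equivalence as $h(\psi_ty)=\sigma_{\tau(t,y)}h(y)$. There are no fixed points. So for some $t_0>0$ the orbits of $\sigma$ are injective on intervals of length $2t_0$, and arcs of duration $t_0$ have diameter bounded below. For small $|t|$ it follows that $|\tau(t,y)|<t_0$, and that $\tau(t,y)$ is the only number in $[-t_0,t_0]$ satisfying the equation. Hence $\tau$ is continuous for small $|t|$, and then for all $t$ by the cocycle identity. In particular $\tau(t,y)/t$ lies between two positive constants for $t\ge1$.

For $g\in C(\Lambda)$ put $\tilde g(y)=\int_0^{\tau(1,y)}g(\sigma_sh(y))\,ds$. Then
$$
\int_0^t\tilde g(\psi_sy)\,ds=\int_0^{\tau(t,y)}g(\sigma_sh(y))\,ds+O(1).
$$
Therefore $\Theta(\nu)(g)=\nu(\tilde g)/\nu(\tilde1)$ defines a continuous map from $\psi$-invariant to $\sigma$-invariant probability measures. It sends periodic measures to periodic measures, and segments onto segments. If $h(y)$ is a generic point of an ergodic measure $\mu$, then $\Theta$ sends any limit of the empirical measures of $y$ to $\mu$. So the image of $\Theta$ is compact, convex, and contains all ergodic measures. Thus $\Theta$ is onto, and the lemma follows.
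\end{proof}

\section{Reducing the main theorems to two technical results}

The first technical theorem passes from the finite-dimensional equations near $F$ to the linearization of $F$ itself. It is proved in Section 4.

\begin{Theorem}\label{Thm:robust}
Assume that all critical elements of all finite-dimensional equations close to $F$ are hyperbolic. Then all critical elements of $F$ are hyperbolic. Moreover, every compact invariant set $\Lambda\subset\cA(F)$ without equilibria has the following property.

{\rm(R)} There is $\eps>0$ such that $\Psi^\beta$ is hyperbolic for every periodic $\xi\in\Lambda$ and every linear perturbation along $\xi$ with $\|\beta\|\le4\eps$.
\end{Theorem}

The second one is proved in Section 5.

\begin{Theorem}\label{Thm:crit}
Let $\Lambda\subset\cA(F)$ be a compact invariant set without equilibria which satisfies {\rm(R)} and is the support of an invariant measure. If every invariant probability measure on $\Lambda$ is a limit of periodic measures on $\Lambda$ whose periods tend to infinity, then $\Lambda$ is hyperbolic.
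\end{Theorem}

Together they give Theorem C at once. For Theorems A and B, let $Z$ stand for $\CR$ or $\Omega$. Let $\cU$ be a small open ball around $F$ such that $Z(G)$ is equivalent to $Z(F)$ for all $G\in\cU$.

\begin{Lemma}\label{Lem:finite}
If $G\in\cU$ is finite-dimensional, then $Z(G)$ is a finite disjoint union of hyperbolic equilibria and basic sets of its ordinary differential equation.
\end{Lemma}

\begin{proof}
Let $X=L+g$ be the vector field on $V_n$. Its attractor $K(G)$ has a smooth proper Lyapunov function $\ell\ge0$ on its basin, vanishing exactly on $K(G)$, with $X\ell<0$ elsewhere \cite{Wi}. After scaling $\ell$, the compact manifold $N=\{\ell\le1\}$ lies in the region where $G=gP_n$. Put $N_0=\{\ell\le1/2\}$.

Outside $N_0$, interpolate between $X$ and $-\nabla\ell$, so that the field equals $-\nabla\ell$ near $\partial N$. Glue two copies of $N$ along the boundary, using the flow of $\nabla\ell$ as a collar, and reverse time on the second copy. We get a $C^1$ vector field $Y_0$ on a closed manifold.

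Let $Y$ be close to $Y_0$. Its chain recurrent set lies in the two copies of $N_0$. On the first copy $Y=X+h$, where $h$ extends to a $C^1$-small map supported in $N$. Then $G+hP_n\in\cU$. By Lemma \ref{Lem:usc} this equation is finite-dimensional, and its attractor is the maximal invariant set of $Y$ in $N_0$. By the product structure, $Z(G+hP_n)$ is the part of $Z(Y)$ in this copy. The same holds for $-Y$ on the second copy. So $Z(Y)$ is equivalent to the disjoint union of $Z(F)$ and its time reversal, for every $Y$ close to $Y_0$.

If $Z=\Omega$, this says that $Y_0$ is $\Omega$-stable. If $Z=\CR$, then by Lemma \ref{Lem:gen} the critical elements are dense in $\CR(Y)$ for some $Y$, and hence by equivalence for all $Y$ close to $Y_0$. So $\CR(Y)=\Omega(Y)$, and again $Y_0$ is $\Omega$-stable. Theorem \ref{Thm:hay} concludes the proof.
\end{proof}

\noindent{\bf Proof of Theorems A and B.} By Lemma \ref{Lem:gal}, $\cU$ contains a finite-dimensional equation. By Lemma \ref{Lem:finite}, $Z(F)$ is therefore a finite disjoint union of compact invariant sets, each equivalent to an equilibrium or to a basic set. They are transitive, and their critical elements are dense.

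Lemma \ref{Lem:finite} also gives the hypothesis of Theorem \ref{Thm:robust}. So the pieces which are critical elements are hyperbolic. Each other piece contains no equilibrium and satisfies (R). By Lemma \ref{Lem:sig} and Theorem \ref{Thm:crit} it is hyperbolic. \hfill$\Box$

\vskip 4mm
\noindent{\bf Proof of Corollary D.} Both equations have a global attractor \cite{Ha,Te}, and we take for $U$ a large ball.

For Navier--Stokes, let $A$ be the Stokes operator with no-slip condition on the space $H$ of divergence-free $L^2$ fields. Let $L$ be $-A$ times the viscosity, and $V=D(A^\alpha)$ with $1/2<\alpha<1$. The nonlinearity is a continuous quadratic polynomial from $D(A^{\alpha'})$ to $H$ for $1/2<\alpha'<\alpha$, and $V$ embeds compactly in $D(A^{\alpha'})$. So it belongs to $\cX^1(U)$.

For $w_{tt}+\gamma w_t-\Delta w=f(w)$, with $\gamma>0$ and Dirichlet condition, take $V=H=H^1_0\times L^2$. The hypotheses are $f\in C^1$, $\limsup_{|s|\to\infty}f(s)/s\le0$, and $|f'(s)|\le C(1+|s|^p)$ with $0<p<2$. The nonlinearity $(w,w_t)\mapsto(0,f(w))$ is $C^1$ and factors through the compact embedding $H^1_0\subset L^{2p+2}$. In both cases $P_n$ is the spectral projection. \hfill$\Box$

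\section{Analysis of critical elements}

In this section $\Lambda$ is a compact invariant set without equilibria, or a single equilibrium. We first prove Theorem \ref{Thm:robust}, and then deduce from (R) estimates which are uniform over the periodic orbits.

\begin{Lemma}\label{Lem:qc}
There are $\eps_0,t_*>0$ and an integer $D$ such that the following hold for each critical element in $\Lambda$ and $\|\beta\|\le\eps_0$.
\begin{enumerate}
\item The return map has essential spectral radius less than $1$, and fewer than $D$ eigenvalues of modulus at least $1$, counted with multiplicity.
\item If $E\subset\cN_s$ has codimension at most $D$ in $V$, then $\|\Psi^\beta(t,s)|_E\|\ge1/2$ for $0\le t-s\le t_*$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix $t_0$ with $\|S(t_0)\|\le1/4$. By Lemma \ref{Lem:reg} and compactness, there is $j_0$ such that the $j_0$-th singular value of $\Psi_{t_0}$ is at most $1/2$ on $\Lambda$. For small $\eps_0$, that of $\Psi^\beta(s+t_0,s)$ is at most $3/4$. So these operators have essential norm at most $3/4$, and for large $D$ they at least halve all $D$-dimensional volumes. This gives item 1.

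Fix $n$ with $\dim V_n>D$. Then $E$ contains a unit vector $v\in V_n$. As $t-s\to0$, the solution starting at $v$ at time $s$ stays close to $v$, and $\|\pi_t-\pi_s\|\to0$, uniformly in all the data. This gives item 2.
\end{proof}

\noindent{\bf Proof of Theorem \ref{Thm:robust}.} Let the hypothesis hold in the ball of radius $r$ around $F$, and let $\xi\in\Lambda$ be a critical element. The following claim is a version of Franks' lemma \cite{Fr}.

\begin{Claim}
Let $\beta_0,\beta_1$ be norm continuous linear perturbations of finite rank, with norms at most $r/10$. If $\Psi^{\beta_0}$ and $\Psi^{\beta_1}$ are hyperbolic, then they have the same index.
\end{Claim}

\begin{proof}[Proof of Claim]
Take $G_n$ from Lemma \ref{Lem:gal}, and suppose first that $\xi$ is periodic. It is an embedded closed $C^1$ curve, and so is $P_j\xi$ for some $j$. The functions $k_n=P_nF(\xi)-P_nF(P_n\xi)$ tend to $0$ in $C^1(\RR/T\mathbb Z,H)$. In $V_j$, fix a $C^1$ map $\vartheta$ from a neighborhood of the curve to $\RR/T\mathbb Z$ with $\vartheta(P_j\xi(t))=t$. Fix a cutoff $\chi$ supported in this neighborhood and equal to $1$ near the curve. For $n\ge j$ and $x\in V_n$ put
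$$
h_n(x)=\chi(P_jx)\,k_n(\vartheta(P_jx)).
$$
Then $h_nP_n\to0$ in $\cX^1(U)$, and $P_n\xi$ is a solution of $G_n+h_nP_n$ for large $n$.

For $i=0,1$ let $B_{n,i}(t)=P_n\beta_i(t)\pi_{n,t}$, where $\pi_{n,t}$ is the orthogonal projection of $V_n$ onto the complement of $P_n\dot\xi(t)$. It vanishes on the tangent of the curve $P_n\xi$. By Whitney's extension theorem there is a $C^1$ map $g_{n,i}:V_n\to V_n$ with value $0$ and derivative $B_{n,i}$ along this curve. Multiply it by a cutoff which equals $1$ near the curve, is supported in its $\rho$-neighborhood, and has gradient at most $2/\rho$. As $\rho\to0$, the product tends to $0$ uniformly and its derivative is bounded by $3\|\beta_i\|+o(1)$. We fix a small $\rho$, depending on $n$, and keep the name $g_{n,i}$.

By Lemma \ref{Lem:gal}, for large $n$ the equations
$$
G_{n,\lambda}=G_n+\big(h_n+(1-\lambda)g_{n,0}+\lambda g_{n,1}\big)P_n,\qquad0\le\lambda\le1,
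$$
are finite-dimensional and within $r$ of $F$. All of them have the periodic solution $P_n\xi$. It is hyperbolic for every $\lambda$, so its index does not depend on $\lambda$. On the other hand $DG_{n,i}(P_n\xi(t))\to DF(\xi(t))+\beta_i(t)$ in norm, uniformly in $t$. So the return maps for $\lambda=i$ converge in norm to $\Psi^{\beta_i}(T,0)$, and the two indices agree.

For an equilibrium the proof is the same, with the curve reduced to a point and $h_n$ equal to the constant $k_n$.
\end{proof}

Put $8\eps=\min\{\eps_0,r/10\}$. Suppose that $\|\beta\|\le4\eps$ and that $\Psi^\beta$ is not hyperbolic. By Lemma \ref{Lem:qc} the return map has an eigenvalue of modulus $1$. It gives a continuous invariant family of subspaces of dimension $1$ or $2$. Compose $\beta$ on the right with the orthogonal projection onto this family. The eigenvalue persists, and $\beta$ becomes norm continuous and of finite rank, with no larger norm.

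Let $E_t$ be the spectral subspace of the new return map at time $t$ for the unit circle. It is finite-dimensional, nonzero and continuous in $t$. Let $q_t$ be the orthogonal projection onto it. By (Q), passing to $\beta\pm\eps q$ multiplies the return map on $E_0$ by $\e^{\pm\eps T}$ and does not change it on $\cN_0/E_0$. So both perturbations are hyperbolic, with different indices. This contradicts the claim.

Taking for $\Lambda$ a single critical element and $\beta=0$ gives the first assertion. \hfill$\Box$

\vskip 4mm
From now on $\Lambda$ has no equilibria and satisfies (R), with $4\eps\le\eps_0$. Changing the unit of time, we assume that $t_*=4$. We consider only periodic orbits with $T\ge\max\{5,8/\eps\}$. The letter $C$ denotes constants which do not depend on the orbit or on the perturbation.

We say that $\Psi^\beta$ has \emph{level $j$} if $\|\beta\|\le j\eps$. Along a given orbit, all systems of level $4$ are hyperbolic, and by connectedness they have the same index. When one system is fixed we drop $\beta$ from the notation. We write $\cN^s_t\oplus\cN^u_t$ for its splitting and $\Pi^s_t,\Pi^u_t$ for the projections. We write $\Psi^s$ and $\Psi^u$ for the restrictions of $\Psi$, so that $\Psi^u(t,s)$ is defined also for $t<s$. By (Q) and the equality of the indices, an additional perturbation with values in $\cN^s$ keeps $\cN^s$ as the stable bundle, and likewise for $\cN^u$.

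The next lemma describes the perturbations which we can make.

\begin{Lemma}\label{Lem:window}
There is $\kappa\in(0,1)$ with the following property. Take a system of level $j\le3$, and put $A=\Psi(a+1,a)$. Let $J:\cN_{a+1}\to\cN_a$ satisfy $\|J\|\le\kappa$. Then there is an additional perturbation of norm at most $\eps$, supported in $[a,a+1]$ modulo $T$, which replaces $A$ by $A+AJA$. If $J$ takes values in $\cN^s$ or $\cN^u$, so does the perturbation.
\end{Lemma}

\begin{proof}
The norms $\|\Psi(t,s)\|$, $0\le t-s\le1$, are bounded by some $M_1\ge1$. Choose $\kappa$ with $\kappa M_1\le1/2$ and $4\kappa M_1^2\le\eps$. Put $J'=\sum_{i\ge1}(-JA)^{i-1}J/i$. Then $\|J'\|\le2\kappa$ and $\exp(J'A)=I+JA$. Take a continuous function $0\le\rho\le2$ of integral $1$, supported in $[a,a+1]$, and let
$$
\beta'(t)=\rho(t)\,\Psi(t,a)J'\,\Psi(a+1,t)\pi_t.
$$
By \eqref{eq:duh}, the perturbed solutions are $\Psi(t,a)z(t)$ with $\dot z=\rho J'Az$. So $A$ is replaced by $A\exp(J'A)$.
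\end{proof}

This can be done simultaneously on intervals with disjoint interiors modulo $T$, and raises the level by one. All our estimates come from the following bound.

\begin{Lemma}\label{Lem:green}
For every system of level $2$ and every $a$,
\begin{align}
\|\Psi(a+1,a)\Pi^u_a\|&\le C,\label{eq:g0}\\
\|\Psi(a+T+1,a)\Pi^s_a\|&\le C\e^{-\eps T/2},\label{eq:g1}\\
\|\Psi^u(a+1,a+T)\Pi^u_a\|&\le C\e^{-\eps T/2}.\label{eq:g2}
\end{align}
\end{Lemma}

\begin{proof}
Let $A=\Psi(a+1,a)$ and $R=\Psi(a+T,a)$. Take a unit vector $w\in\cN_a$ and a unit functional $\ell$ on $\cN_{a+1}$. Lemma \ref{Lem:window} with $J=b\,w\otimes\ell$, where $b\in[-\kappa,\kappa]$, gives a system of level $3$ with return map $R_b=R+b\,Rw\otimes\ell A$. Adding $\lambda\pi_t$ with $|\lambda|\le\eps$ multiplies it by $\e^{\lambda T}$. By (R), $I-zR_b$ is therefore invertible for all complex $z$ with $\e^{-\eps T}\le|z|\le\e^{\eps T}$. This means that on this annulus the holomorphic function
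$$
\phi(z)=\ell A(I-zR)^{-1}zRw
$$
never takes the value $1/b$. So it omits all real values of modulus at least $1/\kappa$. Since $\phi$ is real on the real axis, $|\phi|<1/\kappa$ there.

Let $\e^{-\eps T/2}\le\varrho\le\e^{\eps T/2}$. The function $\zeta\mapsto\phi(\varrho\e^\zeta)$ is holomorphic for $|\zeta|<4$, omits $\pm1/\kappa$, and is bounded by $1/\kappa$ at $0$. By Schottky's theorem it is bounded for $|\zeta|\le\pi$ by a constant depending only on $\kappa$. Thus $|\phi|\le C$ on the circle $|z|=\varrho$. Now
$$
\phi(z)=\sum_{i\ge1}z^i\,\ell AR^i\Pi^sw-\sum_{i\ge0}z^{-i}\,\ell AR^{-i}\Pi^uw.
$$
Cauchy's estimates for the coefficients of $z^0$, $z$ and $z^{-1}$ give the three inequalities.
\end{proof}

\begin{Lemma}\label{Lem:product}
Take a system of level $1$, and times $a_0<a_1<\dots<a_q=a_0+T$ with gaps at least $1$. Then
\begin{equation}\label{eq:ps}
\prod_{i=0}^{q-1}\kappa\,\|\Psi^s(a_{i+1}+1,a_i)\|\le C\e^{-\eps T/2},
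\end{equation}
and, if the index is positive,
\begin{equation}\label{eq:pu}
\prod_{i=0}^{q-1}\frac\kappa2\,\|\Psi^u(a_i+1,a_{i+1})\|\le C\e^{-\eps T/2}.
\end{equation}
In particular $\|\Psi^s(a+T,a)\|\le C$.
\end{Lemma}

\begin{proof}
For $0<i<q$ take $J_i=\kappa\,w_i\otimes\ell_i$, with a unit vector $w_i\in\cN^s_{a_i}$ and a unit functional $\ell_i$. Apply Lemma \ref{Lem:window} on $[a_i,a_i+1]$ with $e_iJ_i$, where $e_i=\pm1$. The stable bundle does not change. By \eqref{eq:g1}, the perturbed map from $\cN^s_{a_0}$ to $\cN^s_{a_q+1}$ has norm at most $C\e^{-\eps T/2}$.

This map is affine in each $e_i$. Multiply it by $e_1\cdots e_{q-1}$ and average over the signs. We get the same bound for
$$
\Psi^s(a_q+1,a_{q-1})\,J_{q-1}\,\Psi^s(a_{q-1}+1,a_{q-2})\cdots J_1\,\Psi^s(a_1+1,a_0).
$$
The supremum of this norm over the $w_i$ and $\ell_i$ is $\kappa^{q-1}$ times the product of the norms of the blocks. This proves \eqref{eq:ps}. Taking $q=2$ and $a_1=a_0+T-1$, and using item 2 of Lemma \ref{Lem:qc} for the second block, we get $\|\Psi^s(a_0+T,a_0)\|\le C$.

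For \eqref{eq:pu}, let $A_i=\Psi^u(a_i+1,a_i)$, and let $X_i:\cN^u_{a_i+1}\to\cN^u_{a_i}$ have norm $\kappa/2$. Let $J_i$ equal $-(I+X_iA_i)^{-1}X_i$ on $\cN^u_{a_i+1}$ and $0$ on its orthogonal complement. Then $\|J_i\|\le\kappa$, and on the unstable bundle
$$
(A_i+A_iJ_iA_i)^{-1}=A_i^{-1}+X_i.
$$
Do this with $e_iX_i$ in place of $X_i$, apply \eqref{eq:g2}, and average over the signs as before. We obtain the bound $C\e^{-\eps T/2}$ for
$$
\Psi^u(a_0+1,a_1)\,X_1\,\Psi^u(a_1+1,a_2)\cdots X_{q-1}\,\Psi^u(a_{q-1}+1,a_q).
$$
Optimizing over $X_i$ of rank one gives \eqref{eq:pu}.
\end{proof}

\begin{Lemma}\label{Lem:dom}
For every system of level $1$ and positive index, $\|\Pi^u_a\|\le C$ and $\|\Psi^u(a,a+t)\|\le C$ for $0\le t\le1$. Moreover,
$$
\|\Psi^s(a+t,a)\|\cdot\|\Psi^u(a,a+t)\|\le C\qquad\text{for }0\le t\le T.
$$
\end{Lemma}

\begin{proof}
We may take $a=0$. Let $A=\Psi(1,0)$ and $R=\Psi(T,0)$. Fix a unit vector $w\in\cN^s_0$ and a unit functional $\ell$ on $\cN^u_2$. Put $\ell_t=\ell\circ\Psi^u(2,t)$, and for $1\le t\le T$ define
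$$
\Gamma_t=b\,\Psi(t,0)w\otimes\ell_t:\ \cN^u_t\to\cN^s_t,
$$
where $b>0$ will be small. The graphs of the $\Gamma_t$ are carried into each other by $\Psi$ on $[1,T]$. To close them up, let
$$
J=b\,(w\otimes\ell_1-Rw\otimes\ell_{T+1})\,\Pi^u_1.
$$
By \eqref{eq:g0}, \eqref{eq:g2} and the last assertion of Lemma \ref{Lem:product}, $\|J\|\le Cb$. Fix a uniform $b$ with $\|J\|\le\kappa$. For $x\in\cN^u_0=\cN^u_T$ we have $\ell_T(x)=\ell_{T+1}(Ax)$, and hence
$$
(A+AJA)(x+\Gamma_Tx)=Ax+\Gamma_1Ax.
$$

So the system of level $2$ given by Lemma \ref{Lem:window} has stable bundle $\cN^s$, and the graph of $\Gamma_t$ is an invariant complement. Its unstable projection for $t\in[1,T]$ is therefore $(I+\Gamma_t)\Pi^u_t$. Apply \eqref{eq:g0} at a time $t\in[2,T-1]$ to both systems and subtract. We get $\|\Psi(t+1,t)\Gamma_t\|\le C$. Taking the supremum over $w$ and $\ell$,
\begin{equation}\label{eq:pre}
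\|\Psi^s(t+1,0)\|\cdot\|\Psi^u(2,t)\|\le C,\qquad2\le t\le T-1.
\end{equation}

For $t=3$, item 2 of Lemma \ref{Lem:qc} gives $\|\Psi^u(2,3)\|\le C$. The origin of time is arbitrary, so $\|\Psi^u(a,a+1)\|\le C$ for all $a$. Composing with a forward map gives the bound for $0\le t\le1$. Next,
$$
\Pi^u_a=\Psi^u(a,a+1)\Psi(a+1,a)\Pi^u_a
$$
is bounded by \eqref{eq:g0}. The last assertion now follows from \eqref{eq:pre}.
\end{proof}

We collect the conclusions for the unperturbed flow. They are the analogues of Liao's estimates \cite{Li}; compare \cite[L.~2.1]{SGW}. On a periodic orbit we regard $\Pi^s$ and $\Pi^u$ as operators on $V$ which vanish on $\dot\xi(0)$. We put
$$
m_t(\xi)=\|(\Psi_t(\xi)|_{\cN^u})^{-1}\|^{-1}.
$$
Statements about $m_t$ are omitted when the index is $0$.

\begin{Proposition}\label{Prop:unif}
There are $C,\eta,T_0>0$ and an integer $p\ge2$ such that, on every periodic orbit in $\Lambda$ of period at least $T_0$, the following hold.
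\begin{enumerate}
\item $\|\Pi^u\|\le C$, $m_t\ge C^{-t-1}$, and $\|\Psi_t|_{\cN^s}\|\le C\e^{-\eta t}m_t$ for all $t\ge0$.
\item The averages over the orbit of the functions
$$
\varphi^s=\log\max\{\|\Psi_p|_{\cN^s}\|,(\kappa/2)^p\},\qquad\varphi^u=-\log m_p
$$
are at most $-1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The first two bounds are in Lemma \ref{Lem:dom}. For a small uniform $\eta>0$, the perturbation $\beta=-2\eta\Pi^u$ has level $1$. It keeps the splitting and $\Psi^s$, and multiplies $\Psi^u(t,0)$ by $\e^{-2\eta t}$. Lemma \ref{Lem:dom} applied to it gives $\|\Psi_t|_{\cN^s}\|\le C\e^{-2\eta t}m_t$ for $t\le T$. If $C\e^{-\eta T_0}\le1$, item 1 follows by submultiplicativity.

For $\varphi^s$, cut $[a,a+T]$ into $q$ intervals of length $p-1$ and a remainder of length in $[p-1,2p-2)$. Subdivide the remainder into intervals of length between $1$ and $2$. If the block in \eqref{eq:ps} belonging to one of the first $q$ intervals has norm less than $(\kappa/2)^p$, subdivide this interval into unit intervals. By Lemma \ref{Lem:qc}, each of the short intervals contributes at least $\kappa/2$ to the product in \eqref{eq:ps}. Thus
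$$
\sum_{i=0}^{q-1}\varphi^s(\sigma_{a+i(p-1)}\xi)\le-\frac{\eps T}2+q\log\frac1\kappa+O_p(1).
$$
Averaging over $a$ shows that the mean of $\varphi^s$ is at most
$$
-\frac{\eps(p-1)}2+\log\frac1\kappa+O_p(1/T).
$$

For $\varphi^u$, use \eqref{eq:pu} with gaps $p+1$ and one last gap in $[p+1,2p+2)$. The last block is bounded below, since the forward maps are bounded. So the mean of $\varphi^u$ is at most $-\eps(p+1)/2+\log(2/\kappa)+O_p(1/T)$. It remains to choose first $p$ and then $T_0$ large.
\end{proof}

\section{Hyperbolicity of invariant sets without equilibria}

In this section we prove Theorem \ref{Thm:crit}. For $0\le k<D$, let ${\rm Per}_k$ be the union of the periodic orbits in $\Lambda$ with index $k$ and period at least $T_0$. Let $\Lambda_k$ be its closure. The Grassmannian of $V$ is not compact, so we cannot extend the splitting to $\Lambda_k$ by extracting subsequences. We use the domination instead.

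\begin{Lemma}\label{Lem:ext}
The projection $\Pi^u$ is uniformly continuous in norm on ${\rm Per}_k$. Hence the splitting extends to a continuous invariant splitting $\cN=\cN^s_k\oplus\cN^u_k$ over $\Lambda_k$, with $\dim\cN^u_k=k$, which satisfies item 1 of Proposition \ref{Prop:unif}.
\end{Lemma}

\begin{proof}
We may assume $k>0$. Fix $t>0$, and let $\xi,\xi'\in{\rm Per}_k$. Below, $o(1)$ tends to $0$ with the distance between $\xi$ and $\xi'$, uniformly for this fixed $t$, while $C$ does not depend on $t$.

Choose a line in $\cN^u(\xi)$ on which the expansion of $\Psi_t(\xi)$ equals $m_t(\xi)$. The two unstable spaces have the same dimension. So there is a unit vector $v\in\cN^u(\xi')$ with $\Pi^u(\xi)v$ in this line. By domination $|\Psi_t(\xi)v|\le Cm_t(\xi)$, and so $m_t(\xi')\le Cm_t(\xi)+o(1)$. Since $m_t\ge C^{-t-1}$, the ratio $m_t(\xi')/m_t(\xi)$ is at most $C+o(1)$.

By invariance of the splittings,
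\begin{align*}
\|\Pi^u(\xi)\Pi^s(\xi')\|&\le\frac{C\|\Psi_t(\xi)\Pi^s(\xi')\|}{m_t(\xi)}\le C\e^{-\eta t}\frac{m_t(\xi')}{m_t(\xi)}+o(1),\\
\|\Pi^s(\xi)\Pi^u(\xi')\|&\le\frac{C\|\Pi^s(\xi)\Psi_t(\sigma_{-t}\xi')\|}{m_t(\sigma_{-t}\xi')}\le C\e^{-\eta t}\frac{m_t(\sigma_{-t}\xi)}{m_t(\sigma_{-t}\xi')}+o(1).
\end{align*}
Since $\Pi^s+\Pi^u=\pi$ is uniformly continuous,
$$
\Pi^u(\xi)-\Pi^u(\xi')=\Pi^u(\xi)\Pi^s(\xi')-\Pi^s(\xi)\Pi^u(\xi')+o(1).
$$
The norm of this difference is thus at most $C\e^{-\eta t}+o(1)$, and $t$ is arbitrary.
\end{proof}

The functions $\varphi^s,\varphi^u$ therefore extend to continuous functions $\varphi^s_k,\varphi^u_k$ on $\Lambda_k$. Let $\cM$ be the set of invariant probability measures on $\Lambda$. Put
$$
\cM_k=\Big\{\mu\in\cM:\ \mu(\Lambda_k)=1,\ \int\varphi^s_k\,d\mu\le-1,\ \int\varphi^u_k\,d\mu\le-1\Big\},
$$
omitting the last condition when $k=0$. We now show that the index is homogeneous.

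\begin{Lemma}\label{Lem:homog}
Under the hypotheses of Theorem \ref{Thm:crit}, $\cM=\cM_k$ for some $k$.
\end{Lemma}

\begin{proof}
Each $\cM_k$ is closed. By Proposition \ref{Prop:unif}, their finite union contains all periodic measures of period at least $T_0$. These are dense, so the union is $\cM$.

Let $k<k'$. At each point of $\Lambda_k\cap\Lambda_{k'}$, the space $\cN^u_{k'}$ meets $\cN^s_k$ nontrivially, because $\cN^s_k$ has codimension $k$ in $\cN$. Hence $\varphi^s_k+\varphi^u_{k'}\ge0$ on this intersection, and $\cM_k\cap\cM_{k'}=\varnothing$. Since $\cM$ is convex, it is connected, and only one $\cM_k$ is nonempty.
\end{proof}

\noindent{\bf Proof of Theorem \ref{Thm:crit}.} Take $k$ from Lemma \ref{Lem:homog}. Some invariant measure has full support, so $\Lambda_k=\Lambda$. For all large $t$ and all $\xi\in\Lambda$,
$$
\frac1t\int_0^t\varphi^s_k(\sigma_r\xi)\,dr\le-\frac12,
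$$
since otherwise a limit of empirical measures would lie outside $\cM_k$. Take $t=qp$ with $q$ a large integer. For some $a\in[0,p]$ we get
$$
\sum_{i=0}^{q-1}\varphi^s_k(\sigma_{a+ip}\xi)\le-\frac q2.
$$
Therefore $\|\Psi_{(q+1)p}|_{\cN^s_k}\|\le C\e^{-q/2}$ on $\Lambda$. If $k>0$, the same argument for $\varphi^u_k$, together with the lower bound on $m_t$, gives
$$
\|(\Psi_{(q+1)p}|_{\cN^u_k})^{-1}\|\le C\e^{-q/2}.
$$
By Lemma \ref{Lem:normal}, $\Lambda$ is hyperbolic. \hfill$\Box$

\begin{thebibliography}{99}
\small
\bibitem{AMS} N. Aoki, K. Moriyasu and N. Sumi, $C^1$-maps having hyperbolic periodic points, {\em Fund. Math.} 169 (2001), 1--49.
\bibitem{BK} P. Berger and A. Kocsard, Structural stability of the inverse limit of endomorphisms, arXiv:1306.6799.
\bibitem{BR} P. Berger and A. Rovella, On the inverse limit stability of endomorphisms, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 30 (2013), 463--475.
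\bibitem{BM} N. Bernardes and A. Messaoudi, Shadowing and structural stability for operators, {\em Ergodic Theory Dynam. Systems} 41 (2021), 961--980.
\bibitem{BC} C. Bonatti and S. Crovisier, R\'ecurrence et g\'en\'ericit\'e, {\em Invent. Math.} 158 (2004), 33--104.
\bibitem{COP} A. Castro, K. Oliveira and V. Pinheiro, Shadowing by non-uniformly hyperbolic periodic points and uniform hyperbolicity, {\em Nonlinearity} 20 (2007), 75--85.
\bibitem{Cr} S. Crovisier, Periodic orbits and chain-transitive sets of $C^1$-diffeomorphisms, {\em Publ. Math. IH\'ES} 104 (2006), 87--141.
\bibitem{EKZ} A. Eden, V. Kalantarov and S. Zelik, Counterexamples to regularity of Ma\~n\'e projections in the theory of attractors, {\em Russian Math. Surveys} 68 (2013), 199--226.
\bibitem{Fr} J. Franks, Necessary conditions for stability of diffeomorphisms, {\em Trans. Amer. Math. Soc.} 158 (1971), 301--308.
\bibitem{GW} S. Gan and L. Wen, Nonsingular star flows satisfy Axiom A and the no-cycle condition, {\em Invent. Math.} 164 (2006), 279--315.
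\bibitem{Ha} J. Hale, {\em Asymptotic Behavior of Dissipative Systems}, Amer. Math. Soc., 1988.
\bibitem{HMO} J. Hale, L. Magalh\~aes and W. Oliva, {\em Dynamics in Infinite Dimensions}, second edition, Springer, 2002.
\bibitem{HR} J. Hale and G. Raugel, Regularity, determining modes and Galerkin methods, {\em J. Math. Pures Appl.} 82 (2003), 1075--1136.
\bibitem{Hay} S. Hayashi, Connecting invariant manifolds and the solution of the $C^1$ stability and $\Omega$-stability conjectures for flows, {\em Ann. of Math.} 145 (1997), 81--137; correction, 150 (1999), 353--356.
\bibitem{HP} D. Hinrichsen and A. Pritchard, Stability radii of linear systems, {\em Systems Control Lett.} 7 (1986), 1--10.
\bibitem{LW} B. Lani-Wayda, {\em Hyperbolic Sets, Shadowing and Persistence for Noninvertible Mappings in Banach Spaces}, Pitman Research Notes in Mathematics, 1995.
\bibitem{Li} S. Liao, A basic property of a certain class of differential systems, {\em Acta Math. Sinica} 22 (1979), 316--343.
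\bibitem{M82} R. Ma\~n\'e, An ergodic closing lemma, {\em Ann. of Math.} 116 (1982), 503--540.
\bibitem{M88} R. Ma\~n\'e, A proof of the $C^1$ stability conjecture, {\em Publ. Math. IH\'ES} 66 (1988), 161--210.
\bibitem{Ol} W. Oliva, Morse--Smale semiflows, openness and $A$-stability, {\em Fields Inst. Commun.} 31 (2002), 285--307.
\bibitem{PS} J. Palis and S. Smale, Structural stability theorems, {\em Proc. Sympos. Pure Math.} 14 (1970), 223--231.
\bibitem{Pl} V. Pliss, On a conjecture of Smale, {\em Differ. Uravn.} 8 (1972), 268--282.
\bibitem{Qu} J. Quandt, On inverse limit stability for maps, {\em J. Differential Equations} 79 (1989), 316--339.
\bibitem{SGW} Y. Shi, S. Gan and L. Wen, On the singular-hyperbolicity of star flows, {\em J. Mod. Dyn.} 8 (2014), 191--219.
\bibitem{Si} K. Sigmund, On the space of invariant measures for hyperbolic flows, {\em Amer. J. Math.} 94 (1972), 31--37.
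\bibitem{Te} R. Temam, {\em Infinite-Dimensional Dynamical Systems in Mechanics and Physics}, second edition, Springer, 1997.
\bibitem{Ti} S. Tikhomirov, Generalized hyperbolicity for diffeomorphisms of Banach spaces, arXiv:2510.05499.
\bibitem{WGW} X. Wen, S. Gan and L. Wen, $C^1$-stably shadowable chain components are hyperbolic, {\em J. Differential Equations} 246 (2009), 340--357.
\bibitem{Wi} F. W. Wilson, Smoothing derivatives of functions and applications, {\em Trans. Amer. Math. Soc.} 139 (1969), 413--428.
\end{thebibliography}

\end{document}
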